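\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bd}{\partial}
\newcommand{\fin}{f_{\mathrm{in}}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\nm}[1]{\Vert #1\Vert}

\begin{document}

\title[Dynamics of Large Quantum Systems at Low Density]{Dynamics of Large Quantum Systems at Low Density and a Global-in-Time Derivation of the Boltzmann Equation in $\rr^3$}
\author{Claude}
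\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ quantum particles in $\rr^3$ in the low-density limit, with Maxwell--Boltzmann statistics. The pair potential $\lambda V$ is a radial Schwartz function which does not depend on $N$ and has no definite sign. For $|\lambda|$ below a threshold independent of $N$ and of time, we prove that the Wigner functions of all marginals converge, at every macroscopic time, to tensor powers of the solution of the nonlinear Boltzmann equation with the full quantum cross section. This is a quantum counterpart of the theorems of Lanford and of Illner and Pulvirenti. In this regime, D. Benedetto, F. Castella, R. Esposito and M. Pulvirenti, J. Stat. Phys. \textbf{124}, 951 (2006), had obtained the convergence of a subseries of the perturbative expansion for short times. As in the work of J. Chong, J. Math. Phys. \textbf{62}, 042106 (2021), on attractive condensates, we approximate an evolving coherent state in Fock space norm, and we use smallness and dispersion in place of a sign condition.
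\end{abstract}

\maketitle

\section{Introduction}

A gas is rarefied when its particles fly freely over distances much longer than the range of their interaction and meet only in isolated pairs. If the de Broglie wavelength is comparable with that range, the flights are still classical but the collisions are not. Since the work of Nordheim \cite{Nor} and of Uehling and Uhlenbeck \cite{UU}, such a gas has been described by a Boltzmann equation whose cross section is computed from the two-body Schr\"odinger equation.

For Newtonian particles the passage to the Boltzmann equation is a theorem. Lanford \cite{Lan} proved it for hard spheres and short times, and short-range potentials are treated in \cite{GST, PSS}. Illner and Pulvirenti \cite{IP} reached all times for a sufficiently rarefied cloud expanding into the vacuum. Recently the derivation was extended to the lifespan of a regular solution, by Deng, Hani and Ma \cite{DHM} for hard spheres and in \cite{DJW, OAI} for potentials. These proofs follow the trajectories of the particles. In quantum mechanics there are no trajectories, and different collision histories interfere.

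The quantum problem is posed as follows. In microscopic units, the Hamiltonian is
\begin{align}\label{ham}
H_N=-\frac12\sum_{a=1}^N\Delta_{x_a}+\lambda\sum_{a<b}V(x_a-x_b)\quad\text{on } L^2(\rr^{3N}).
\end{align}
Initially the particles are independent, have momenta of order one, and fill a region of diameter $\eps^{-1}$. In the \emph{low-density limit} the potential $\lambda V$ is fixed and
\begin{align}\label{scaling}
N\to\infty,\qquad N\eps^2=1 .
\end{align}
The density is then of order $\eps$, and a positive fraction of the particles collides in a time of order $\eps^{-1}$. The problem is to prove that the gas obeys the Boltzmann equation on this scale. It is presented as open, even for short times, in the review \cite{BCEP3}, and to our knowledge it has remained so. We solve it for small fixed $\lambda$ and for all macroscopic times.

Our starting point comes from the theory of condensates. In \cite{Chong}, Chong treats attractive bosons by comparing the evolution of a coherent state with an explicit Fock vector. By unitarity, the error is controlled by the residual of that vector, so no lower bound on the Hamiltonian is needed. The residual is controlled globally in time by dispersive decay, which follows from a smallness assumption rather than from a sign. We apply this scheme to a rarefied gas, which becomes a coherent state once the one-particle variables are doubled. The new difficulty is that the number of excitations is of order $N$, whereas in a condensate it is of order one.

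\section{Earlier Results and Main Statements}

\subsection{Background and Earlier Results}
Throughout, $V$ is a real radial Schwartz function, $\lambda\in\rr$, $p=-i\nabla$, and
\begin{align*}
\eps=N^{-1/2},\qquad T=\eps^{-1},\qquad K=\lfloor\log T\rfloor .
\end{align*}
We write $t$ for microscopic and $\tau=\eps t$ for macroscopic time. The rescaled \emph{Wigner function} of an operator $X$ on $L^2(\rr^3)$ is
\begin{align*}
W_\eps[X](x,v)=\frac{1}{(2\pi\eps)^3}\int dy\ e^{-iv\cdot y}\,X\Big(\frac x\eps+\frac y2,\frac x\eps-\frac y2\Big),
\end{align*}
and likewise for several particles. By a \emph{Weyl operator} we mean $A=e^{i(\eps\theta\cdot x+b\cdot p)}$ with $\theta,b\in\rr^3$ fixed. Then $\Tr(AX)=\int dxdv\ e^{i(\theta\cdot x+b\cdot v)}W_\eps[X]$.

Let $\kappa=\sup_x\int dy\,|V(y)|/(4\pi|x-y|)$. If $|\lambda|\kappa<1$, $q\in\rr^3$ and $\eta\ge0$, the Born series solves
\begin{align}\label{LS}
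\psi^\eta_q=e^{iq\cdot x}-\lambda(-\Delta-|q|^2-i\eta)^{-1}V\psi_q^\eta
\end{align}
in $L^\infty$, where $\eta=0$ stands for the boundary value. We set
\begin{align*}
\mathcal T^\eta(q',q)=\lambda\int dx\ e^{-iq'\cdot x}V(x)\psi^\eta_q(x).
\end{align*}
The differential cross section is $|\mathcal T^0/4\pi|^2$, and the Boltzmann equation reads
\begin{subequations}\label{boltz}
\begin{align}
&\bd_\tau f+v\cdot\nabla_xf=Q(f,f),\qquad f(0)=\fin,\\
&Q(f,g)(v)=\int_{\rr^3\times S^2}dv_*d\omega\ |v-v_*|\Big|\frac{\mathcal T^0(q,q')}{4\pi}\Big|^2\big(f(v')g(v_*')-f(v)g(v_*)\big).
\end{align}
\end{subequations}
Here $q=\frac12(v-v_*)$, $q'=|q|\omega$, $v'=\frac12(v+v_*)+q'$ and $v'_*=\frac12(v+v_*)-q'$.

The closest earlier result is due to Benedetto, Castella, Esposito and Pulvirenti \cite{BCEP2}. In the scaling \eqref{scaling}, for small potentials and short times, they select a subseries of the perturbative expansion and prove that it converges to the solution of \eqref{boltz}. In particular they identify the full Born series in the cross section. The sum of the other terms is not controlled there.

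Most other work concerns the weak-coupling limit, in which the potential tends to zero and only the first Born approximation survives. In that limit there is a term-by-term convergence theorem \cite{BCEP4}, and there are derivations under hypotheses on the $N$-body solution at positive times \cite{ESY, CH}; see also \cite{LS, MNST} for weakly interacting quantum fluids. The linear Boltzmann equation for one particle in a random medium was derived in \cite{EY} at weak coupling and in \cite{EE} at low density.

Let us now bring in the Fock space. Given a density matrix $\gamma$ on $L^2(\rr^3)$, let $\phi$ be the kernel of $\gamma^{1/2}$. It is a unit vector of $\mathfrak h=L^2(\rr^3\times\rr^3)$. This doubling of variables is classical; see \cite{AW}. All operators on $\mathfrak h$ will act on the first variable only. Put
\begin{align*}
V_{ab}(t)=V\big(x_a-x_b+t(p_a-p_b)\big),
\end{align*}
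and let $\Psi_N(t)\in\mathfrak h^{\otimes N}$ solve
\begin{align*}
i\bd_t\Psi_N=\lambda\sum_{a<b}V_{ab}(t)\Psi_N,\qquad\Psi_N(0)=\phi^{\otimes N}.
\end{align*}
Tracing out the second variables of $\Psi_N(t)$ gives the state
\begin{align*}
\Gamma_N(t)=e^{-itH_N}\gamma^{\otimes N}e^{itH_N}
\end{align*}
in the interaction picture. On the bosonic Fock space $\mathcal F$ over $\mathfrak h$, with number operator $\mathcal N$, let $\mathcal V(t)$ act as $\sum_{a<b}V_{ab}(t)$ in each sector. Let $\psi(t)$ solve $i\bd_t\psi=\lambda\mathcal V(t)\psi$, starting from the coherent state of $\sqrt N\phi$. Then
\begin{align}\label{sector}
\mathbf 1_{\mathcal N=N}\,\psi(t)=c_N\Psi_N(t),\qquad c_N=\big(e^{-N}N^N/N!\big)^{1/2}\gtrsim N^{-1/4}.
\end{align}
The use of coherent states in mean-field problems goes back to Hepp \cite{Hepp}; see also \cite{RS}. Grillakis, Machedon and Margetis \cite{GMM} obtained norm approximations by adding pair excitations, and this is the approximation used in \cite{Chong}. We will need excitations of up to $K+1$ particles.

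A \emph{word} of length $n$ on $k$ particles is a sequence $\alpha_1,\dots,\alpha_n$ of two-element subsets of $\{1,\dots,k\}$. Its letters are the edges of a multigraph on $\{1,\dots,k\}$, the \emph{particle graph}, and the word is \emph{connected} if this graph is. For a Weyl operator $A$, acting on particle $1$, let $m_0=\Tr(A\gamma)$ and
\begin{equation}\label{mn}
\begin{aligned}
m_n(t)=\sum_{k\ge2}\frac{(-i)^nN^{k-1}}{(k-1)!}&\sum_{\alpha\text{ connected}}\ \int_{0<t_1<\dots<t_n<t}dt_1\cdots dt_n\\
&\times\Tr\Big(A\big[V_{\alpha_n}(t_n),\dots[V_{\alpha_1}(t_1),\gamma^{\otimes k}]\dots\big]\Big).
\end{aligned}
\end{equation}

\subsection{Main Statements}
We assume that $\gamma=\gamma_\eps\ge0$, $\Tr\gamma_\eps=1$, and
\begin{align}\label{data}
W_\eps[\gamma_\eps]\to\fin\quad\text{in }\mathcal S(\rr^6).
\end{align}

\begin{theorem}\label{main}
There is $\lambda_0>0$, depending only on $V$ and $\fin$, such that the following holds for $|\lambda|\le\lambda_0$. Let $f$ be the global solution of \eqref{boltz} given by Proposition \ref{gwp}, and let $\Gamma_N^{(j)}$ be the $j$-particle marginal of $\Gamma_N$. Then, for every $\tau\ge0$ and every $j\ge1$,
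\begin{align}
W_\eps\big[\Gamma_N^{(j)}(\tau/\eps)\big]\to f(\tau)^{\otimes j}\quad\text{as }N\to\infty .
\end{align}
The convergence is pointwise convergence of Fourier transforms, and hence also holds in $\mathcal S'(\rr^{6j})$.
\end{theorem}

\begin{remark}
Every Schwartz probability density $\fin$ occurs in \eqref{data}. Indeed, let $\gamma_\eps$ be the mixture, with weight $\fin(x,v)$, of the wave packets $(\eps/\pi)^{3/4}e^{iv\cdot y-\eps|y-x/\eps|^2/2}$. Then $W_\eps[\gamma_\eps]$ is the convolution of $\fin$ with a Gaussian of variance $\eps/2$.
\end{remark}

\begin{remark}
Nothing is assumed about the solution at positive times, and $\lambda_0$ does not depend on $\tau$. The potential may be attractive, in which case the ground state energy of $H_N$ is of order $-N^2$. Smallness is used twice: to sum the Born series, as in \cite{BCEP2}, and to let the cloud disperse, as in \cite{IP}. We do not treat large potentials, or initial states with Bose or Fermi statistics.
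\end{remark}

Theorem \ref{main} is deduced from a quantitative law of large numbers. It says that the complete perturbative expansion, cut at order $K$, describes the true dynamics uniformly up to macroscopic times $\eps^{-1}$.

\begin{theorem}\label{lln}
There are $\lambda_0,C>0$, depending only on $V$ and $\fin$, with the following property. Let $|\lambda|\le\lambda_0$ and let $A$ be a Weyl operator. For $N$ large and $0\le t\le N$, we have $|m_n(t)|\le C_AC^n$ for $n\le K$, and
\begin{align}\label{lln-est}
\Big\Vert\Big(\frac1N\sum_{a=1}^NA_a-\sum_{n\le K}\lambda^nm_n(t)\Big)\Psi_N(t)\Big\Vert\le C_AN^{-1/4}.
\end{align}
\end{theorem}

\begin{remark}
Several tools in the proof are borrowed. The exponential ansatz of Section \ref{sec-fock} is that of coupled cluster theory \cite{CK}. Cutting a diagrammatic expansion at logarithmic order, and paying for the number of diagrams by a gain for each irregularity, is the strategy of Deng and Hani \cite{DH} for the wave kinetic equation. The order of integration in Lemma \ref{loop} follows the usual power counting for time-ordered graphs \cite{EY}, and the change of variables in Lemma \ref{gauss} is the pseudo-conformal transformation. The flow in Section \ref{sec-transport} is the heat-flow transport of Kim and Milman \cite{KM}. For transport maps built from power series, and for approximate transport maps, see \cite{Lus, BFG}.
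\end{remark}

From now on $N$ is large, and $C$ denotes constants which depend only on $V$ and $\fin$. The constant $C_A$ may also depend on the Weyl operators involved.

\section{Estimates for the Solution to the Boltzmann Equation}

\subsection{The Collision Operator}
We will meet $Q$ as the limit of a regularized family. For a function $h$ of the relative momentum, let
\begin{equation}\label{Leta}
\begin{aligned}
(\mathcal L^\eta h)(q')={}&2\im\mathcal T^\eta(q',q')\,h(q')\\
&+\int\frac{dq}{(2\pi)^3}\,\frac{2\eta}{(|q|^2-|q'|^2)^2+\eta^2}\,|\mathcal T^\eta(q',q)|^2h(q).
\end{aligned}
\end{equation}
For $\eta=0$ the second fraction means $2\pi\delta(|q|^2-|q'|^2)$. We let $\mathcal L^\eta$ act on functions of $(v,v_*)$ at fixed $v+v_*$, and set $Q^\eta(f,g)=\int dv_*\,\mathcal L^\eta(f\otimes g)$. For $|q|=|q'|$ we have $\mathcal T^0(q,q')=\mathcal T^0(q',q)$, since $V$ is radial. The optical theorem \cite[Section XI.6]{ReSi} states that
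\begin{align*}
-\im\mathcal T^0(q,q)=\frac{|q|}{16\pi^2}\int_{S^2}d\omega\ |\mathcal T^0(|q|\omega,q)|^2 .
\end{align*}
Hence $Q^0=Q$. We write $\mathcal L^\eta=\sum_{n\ge1}\lambda^n\mathcal L_n^\eta$ and $Q^\eta=\sum_{n\ge1}\lambda^nQ_n^\eta$.

\begin{lemma}\label{L1}
The operator $\mathcal L_n^\eta$ has norm at most $C^n$ on $L^1(\rr^3)$, uniformly in $\eta\ge0$, and $\mathcal L_n^\eta\to\mathcal L^0_n$ strongly as $\eta\to0$.
\end{lemma}

\begin{proof}
The kernel of the resolvent in \eqref{LS} is bounded by $(4\pi|x-y|)^{-1}$. So the coefficient $\psi_j$ of $\lambda^j$ in $\psi_q^\eta$ satisfies $|\psi_j|\le\kappa^j$. The coefficient $\mathcal T_{j+1}^\eta(\cdot,q)$ is the Fourier transform of $V\psi_j$. It is bounded by $\kappa^j\nm V_{L^1}$ and continuous in $(\eta,q',q)$. By Plancherel's theorem,
\begin{align*}
\int\frac{dq'}{(2\pi)^3}\frac{\eta\,|\mathcal T^\eta_{j+1}(q',q)|^2}{(|q|^2-|q'|^2)^2+\eta^2}=\im\big\langle V\psi_j,(-\Delta-|q|^2-i\eta)^{-1}V\psi_j\big\rangle,
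\end{align*}
which is at most $\kappa^{2j+1}\nm V_{L^1}$. The norm bound follows by Cauchy--Schwarz. If $h\in C_c(\rr^3\setminus\{0\})$, then $\mathcal L^\eta_nh$ converges pointwise and boundedly, and it is $O(\eta|q'|^{-4})$ for large $q'$. This gives strong convergence.
\end{proof}

\subsection{Decay Estimates and Global Wellposedness}
Let $\mathcal X_\tau$ be the completion of $\mathcal S(\rr^6)$ in the norm
\begin{align*}
\nm f_\tau=\nm f_{L^1(\rr^6)}+\int du\ \sup_x\Big|f\Big(x,\frac{u+x}{1+\tau}\Big)\Big| .
\end{align*}
The quantity $u=(1+\tau)v-x$ is constant along free trajectories. So the free transport $e^{-(\tau-\tau')v\cdot\nabla_x}$ is an isometry from $\mathcal X_{\tau'}$ onto $\mathcal X_\tau$.

In the variables $(x,u)$ we have $\mathcal X_\tau=L^1(du;L^1_x\cap C_0)$. The relative momentum $(u-u_*)/(2+2\tau)$ does not depend on $x$, and $dv_*=(1+\tau)^{-3}du_*$. Norm bounds and strong convergence of operators on $L^1$ extend to vector-valued $L^1$. Thus Lemma \ref{L1} gives the decay estimate
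\begin{align}\label{decay}
\nm{Q_n^\eta(f,g)}_\tau\le\frac{C^n}{(1+\tau)^3}\nm f_\tau\nm g_\tau,
\end{align}
and $Q_n^\eta(f,g)\to Q_n^0(f,g)$ in $\mathcal X_\tau$ as $\eta\to0$. Define $f_0^\eta(\tau)=e^{-\tau v\cdot\nabla_x}\fin$ and
\begin{align}\label{picard}
f_n^\eta(\tau)=\sum_{a+b+c=n,\ a\ge1}\int_0^\tau d\tau'\ e^{-(\tau-\tau')v\cdot\nabla_x}Q_a^\eta\big(f_b^\eta(\tau'),f_c^\eta(\tau')\big).
\end{align}

\begin{prop}\label{gwp}
We have $\nm{f_n^\eta(\tau)}_\tau\le C^{n+1}$ for all $\tau,\eta\ge0$, and $f_n^\eta(\tau)\to f_n^0(\tau)$ in $\mathcal X_\tau$ as $\eta\to0$. For small $\lambda$, the sum $f=\sum\lambda^nf_n^0$ is the unique mild solution of \eqref{boltz} on $[0,\infty)$ with $\sup_\tau\nm{f(\tau)}_\tau<\infty$.
\end{prop}

\begin{proof}
Since $(1+\tau)^{-3}$ is integrable, the numbers $y_n=\sup_\tau\nm{f_n^\eta(\tau)}_\tau$ satisfy $y_n\le\sum C^ay_by_c$. They are dominated by the Taylor coefficients of the analytic solution of $y=y_0+\frac{C\lambda}{1-C\lambda}y^2$, which proves the bound. Convergence follows by induction and dominated convergence. Uniqueness follows from \eqref{decay} and Gr\"onwall's inequality.
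\end{proof}

\section{Estimates for the Cluster Excitations}

Every quantity that we need to estimate is a sum of diagrams of the following kind. Take a word of length $n$ in which each of the $k$ particles occurs. Call the positions $1,\dots,n$ \emph{vertices}. Declare an initial segment of them to be \emph{left} and the others to be \emph{right}. For each particle, join the successive vertices that contain it by directed \emph{open edges}, and join the last one to the first by a \emph{closing edge}. These edges form the \emph{line} of the particle. Each vertex has two incoming and two outgoing edges.

A \emph{diagram} $G$ is an isomorphism class of such graphs, with their lines, closing edges and sides. We fix one word for each diagram and define the amplitude
\begin{align}\label{amp}
\mathcal A_G(t_1,\dots,t_n)=\Tr\big(V_{\alpha_n}(t_n)\cdots V_{\alpha_1}(t_1)\gamma^{\otimes k}\big).
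\end{align}
The choice of word is immaterial, because factors with disjoint pairs commute. A \emph{cluster} is a connected component of the graph formed by the open edges between vertices of the same side. We call $G$ \emph{admissible} if it is connected, $n\le K^4$, and each cluster has at most $3K$ vertices.

Let $\nu$ be the sum of Lebesgue measure on $[0,\infty)$ and a unit mass at an arbitrary point of $[0,\infty)$. The goal of this section is the following global-in-time estimate.

\begin{prop}\label{diagrams}
The admissible diagrams with $n$ vertices satisfy
\begin{align}
\sum_G N^{k(G)-1}\int d\nu^{\otimes n}\ |\mathcal A_G|\le C^n .
\end{align}
If Weyl operators acting on at most four particles are inserted in \eqref{amp} between the left and the right factors, the bound is $C_AC^n$.
\end{prop}

\subsection{Decay Estimates for One Diagram}
Let $G$ be connected. To each time $t_v\ge0$ we associate
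\begin{align*}
\ell_v=1+\eps t_v,\qquad s_v=t_v/\ell_v\in[0,T).
\end{align*}
For an edge $e$ from $u$ to $v$ put $\sigma_e=s_v-s_u$. A \emph{flow} is a real function $p$ on the edges whose incoming and outgoing sums agree at each vertex. The flows form a Euclidean space $Z(G)$ with $|p|^2=\sum_ep_e^2$. Define
\begin{align*}
\Omega(p)=\sum_e\sigma_ep_e^2,\qquad D(G)=|\det(1+i\Omega)|=\prod_j(1+\mu_j^2)^{1/2},
\end{align*}
where $\mu_j\in[-T,T]$ are the eigenvalues of $\Omega$ on $Z(G)$. We use this definition for disconnected diagrams as well.

Call $v$ a \emph{merging vertex} if its two particles are not connected by the letters $\alpha_1,\dots,\alpha_{v-1}$, and a \emph{loop vertex} otherwise. The $k-1$ merging vertices form a spanning tree of the particle graph. Given a flow, let $p_a$ be its value on the closing edge of particle $a$. Let $\ell_v\xi_v$ be its increment at $v$ along the line of the first particle of $\alpha_v$; the other line has the opposite increment. The increments along each line add up to zero, and this determines $\xi_v$ at the merging vertices. So the $p_a$ and the $\xi_v$ of the loop vertices are coordinates on $Z(G)$. In these coordinates, put
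\begin{align*}
\Lambda(p)=\sum_{v=1}^n\xi_v^2+\sum_{a=1}^kp_a^2,\qquad J_G=|\det(\Lambda+i\Omega)| .
\end{align*}
The matrix of $\Lambda$ is bounded below by the identity.

\begin{lemma}\label{gauss}
For nonnegative times,
\begin{align}\label{gauss-est}
|\mathcal A_G|\le C^n\eps^{3(k-1)}J_G^{-3/2}\prod_{v\text{ merging}}\ell_v^{-3}.
\end{align}
For all real times, $|\mathcal A_G|\le C^n\eps^{3(k-1)}$. Inserting Weyl operators as in Proposition \ref{diagrams} costs a factor $C_A$.
\end{lemma}

\begin{proof}
We have $x+t_vp=\ell_v(x+s_v(p-\eps x))$. Conjugation by $e^{-i\eps|x|^2/2}$ therefore turns $V_{ab}(t_v)$ into the free Heisenberg evolution of $V(\ell_v(x_a-x_b))$ at time $s_v$. It turns $\gamma$ into an operator with Wigner function $W_\eps[\gamma](x,v+x)$. The kernel of this operator between the momenta $p$ and $p-\eps\theta$ is a function $g_\eps(\theta,p)$ which is bounded in $\mathcal S(\rr^6)$.

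Write $V(x)=\int d\xi\,\widehat V(\xi)e^{i\xi\cdot x}$ and compute the trace in momentum space. Particle $a$ starts with momentum $p_a$, receives $\pm\ell_v\xi_v$ at each of its vertices, and ends with a momentum that we call $p_a-\eps\theta_a$. We obtain
\begin{align*}
\mathcal A_G=\int\prod_vd\xi_v\prod_adp_a\ e^{i\Theta}\prod_v\widehat V(\xi_v)\prod_ag_\eps(\theta_a,p_a),
\end{align*}
where $e^{i\Theta}$ is the product of the free propagators. Replace the $\xi_v$ of the merging vertices by $\theta_2,\dots,\theta_k$. The reduced incidence matrix of a tree has determinant $\pm1$, so the Jacobian is $\eps^{3(k-1)}\prod\ell_v^{-3}$. For fixed $\theta$, each Cartesian component of the momenta ranges over a translate of $Z(G)$, and the quadratic part of $\Theta$ is $-\frac12\sum_e\sigma_e|p_e|^2$.

By the inversion formula for the windowed Fourier transform, a Schwartz function of $y$ is a superposition of the functions $e^{i\zeta\cdot y-|y-y'|^2/2}$, with total weight bounded by a Schwartz seminorm. Apply this to each $\widehat V$ and each $g_\eps(\theta_a,\cdot)$. The weights are bounded and integrable in $\theta_a$. What remains is a Gaussian integral with quadratic form $\Lambda+i\Omega$ in each Cartesian component. Translate to the maximum of the real part of the exponent. The linear term is then imaginary, and $\re(\Lambda+i\Omega)^{-1}\ge0$. So the integral is at most $C^nJ_G^{-3/2}$ in modulus, which proves \eqref{gauss-est}.

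For the second bound, omit the conjugation and take absolute values. Finally, a Weyl operator can be moved next to $\gamma$. This multiplies the functions $\widehat V$ by linear phases, and $W_\eps[A\gamma]$ is bounded in $\mathcal S$.
\end{proof}

The exponent $\frac32$ in \eqref{gauss-est} is that of the dispersive estimate in $\rr^3$. We spend $\frac54$ of it on time integrations and keep $\frac14$ to pay for the number of diagrams.

\begin{lemma}\label{loop}
We have $J_G\ge3^{-n-1}D(G)$. Moreover, for any values of the merging times,
\begin{align}\label{loop-est}
\int\prod_{v\text{ loop}}d\nu(t_v)\ J_G^{-5/4}\le C^n .
\end{align}
\end{lemma}

\begin{proof}
Since $\ell_v\ge1$, we have $\Lambda(p)\le3|p|^2$. Also $\det\Lambda\ge1$ and $\dim Z(G)=n+1$. The first claim follows from the min-max principle, applied to the positive and to the negative eigenvalues of $\Omega$.

List first the $\xi_v$ of the loop vertices, in increasing order of $v$, and then the $p_a$. The determinant is the product of the successive Schur complements. Each of them equals $\bar x\cdot(\Lambda+i\Omega)x$ for a complex vector $x$ with one coordinate equal to $1$, so its real part is at least $1$. We discard those of the $p_a$.

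Let $v$ be a loop vertex. The span of the coordinate directions up to $\xi_v$ consists of the flows supported on open edges between vertices $\le v$. Indeed, these flows belong to the span, and each loop vertex creates a new cycle through its two incoming edges. For such a flow, the outgoing edges of $v$ carry $0$ and the incoming edges carry $\pm\ell_v\xi_v$. Thus $\Lambda+i\Omega$ is the sum of $(1+2i\ell_v^2s_v)\xi_v^2$ and a second form. As a function of the flow, the second form depends only on $t_1,\dots,t_{v-1}$, and its real part is nonnegative. The Schur complement of $\xi_v$ is therefore
\begin{align*}
1+\ell_v^2\big(2is_v+z_v(t_1,\dots,t_{v-1})\big),\qquad\re z_v\ge0 .
\end{align*}
We integrate in decreasing order of $v$. The atom of $\nu$ contributes at most $1$. With $y=T-s_v=T/\ell_v$, the Lebesgue part is at most
\begin{align*}
C\sup_{y_0\in\rr}\int_0^Tdy\ \frac{T^2}{y^2}\Big(1+\frac{T^2}{y^2}|y-y_0|\Big)^{-5/4}.
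\end{align*}
Where $|y-y_0|\le y/2$, the numbers $y$ and $y_0$ are comparable and the integral is bounded. Elsewhere the integrand is at most $CT^{-1/2}y^{-3/4}$. This proves \eqref{loop-est}.
\end{proof}

\subsection{Skeletons}
The two lemmas bound each term in Proposition \ref{diagrams} by $C^n$. There are factorially many terms, so we must show that most of them are much smaller.

For a set $I$ of vertices, let $G[I]$ be the diagram of the corresponding subword. Each line crosses a cut of $G$ an even number of times. A \emph{$2$-cut} is a cut with exactly two edges; its two sides have exactly one particle in common. A connected diagram without $2$-cuts is a \emph{skeleton}.

If $G$ is connected and $(I_1,I_2)$ is a $2$-cut, then $G[I_1]$ and $G[I_2]$ are connected. We recover the graph $G$ by \emph{splicing} them, that is, by exchanging the heads of an edge of $G[I_1]$ and an edge of $G[I_2]$. Splitting repeatedly, we partition the vertices of $G$ into skeletons $H$. They are admissible if $G$ is.

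\begin{lemma}\label{split}
For any such decomposition,
\begin{align}\label{split-est}
D(G)\ge16^{-n}\prod_H\max\big(1,T^{-3}D(H)\big).
\end{align}
Moreover, the head of a closing edge of $H$ is a merging vertex of $G$.
\end{lemma}

\begin{proof}
By interlacing, $|\det(1+i\Omega)|$ does not increase under restriction to a subspace. Under restriction to a hyperplane it loses at most a factor $1+T^2\le T^3$.

Let $G'$ be obtained from a diagram $G''$ by erasing one vertex. A flow on $G'$ extends to a flow on $G''$ with no increment at that vertex, and with value $0$ on any new line. The extension preserves $\Omega$. It changes the Euclidean form to $1+B$, where $0\le B\le1$ has rank at most two. Hence
\begin{align*}
D(G'')\ge\frac{|\det(1+B+i\Omega)|}{\det(1+B)}\ge\frac{D(G')}{16},
\end{align*}
because $|\det(1-(1+B+i\Omega)^{-1}B)|\le4$.

Next, a flow takes the same value on the two edges of a $2$-cut. So the flow space is isometric to a hyperplane in the direct sum of the flow spaces of the two sides, and $\Omega$ is the sum of the two forms. Splitting thus costs at most $T^3$.

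Now erase all skeletons with $D(H)\le T^3$. Erasing vertices does not increase the size of a cut, so the other skeletons can be separated by cuts with at most two edges. This proves \eqref{split-est}.

For the last claim, let $v$ be the first vertex of $H$ that contains the particle $a$. If $v$ were a loop vertex of $G$, it would lie on a cycle of the particle graph together with earlier letters, one of which contains $a$. A cycle stays on one side of each $2$-cut, since the sides share only one particle. So the cycle would lie in $H$, a contradiction.
\end{proof}

Suppose that the vertices of a skeleton $H$ are partitioned into \emph{cells}. The degree of a cell is the number of edges between it and the other cells. If there are at least two cells, all degrees are even and at least $4$. An edge between two cells is \emph{defective} if one of them has degree at least $6$, or if it is the only edge between them. Let $m$ be the number of defective edges.

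\begin{lemma}\label{cells}
Let $H$ be an admissible skeleton with $n$ vertices. For any nonnegative times, there is a partition into cells such that $|s_u-s_v|\le T^{4/5}$ inside each cell and
\begin{align}
D(H)\ge4^{-n}T^{m/200}.
\end{align}
\end{lemma}

\begin{proof}
Put $a_e=1+i\sigma_e$, and let $U(a)$ be the sum, over the spanning trees of $H$, of the product of the $a_e$ outside the tree. We use the two forms of Kirchhoff's theorem (see \cite{BW}):
\begin{align*}
\det(1+i\Omega)=\frac{U(a)}{U(1,\dots,1)},\qquad U(a)=\det L\,\prod_ea_e .
\end{align*}
Here $L$ is the form $\sum_{e=(u,v)}a_e^{-1}(\varphi_u-\varphi_v)^2$ on functions $\varphi$ modulo constants, which we normalize to vanish at one vertex. Note that $U(1,\dots,1)\le4^n$.

Write $L=L_0-iL_1$, where $L_0$ and $L_1$ have edge weights $|a_e|^{-2}$ and $\sigma_e|a_e|^{-2}$. Let $\omega_j$ be the eigenvalues of $L_1$ relative to $L_0$. Then
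\begin{align*}
|U(a)|=\det L_0\,\prod_e|a_e|\,\prod_j(1+\omega_j^2)^{1/2}.
\end{align*}
For $R\ge1$, take as cells the $b(R)$ components of the graph of edges with $|a_e|\le R$, and put $x(R)=\frac12\sum_B(\deg B-4)_+$. At least $2(b(R)-1)+x(R)$ edges have $|a_e|>R$. A minimal spanning tree for the weights $|a_e|$ has exactly $b(R)-1$ such edges. Moreover, $\det L_0$ is at least the product of $|a_e|^{-2}$ over this tree. Therefore
\begin{align}\label{two-factors}
|U(a)|\ge\exp\Big(\int_1^\infty\frac{dR}R\,x(R)\Big)\prod_j(1+\omega_j^2)^{1/2}.
\end{align}

Let $|U(a)|=T^y$. Both factors in \eqref{two-factors} are at least $1$. So there is $R\in[T^{2/3},T^{3/4}]$ with $x(R)\le12y$, and we use its cells. Inside a cell, $|s_u-s_v|\le nR\le T^{4/5}$. At most $6x(R)\le72y$ edges leave or enter cells of degree at least $6$.

Let $m'$ be the number of the other defective edges. Each is the only edge between two cells of degree $4$. A greedy choice gives $r\ge m'/32$ of them, joining cells $B_i$ and $B_i'$, such that different pairs $\{B_i,B_i'\}$ are disjoint and have no edges between them. The indicator functions of the $B_i$ are $L_0$-orthogonal, with squared $L_0$-norm at most $4R^{-2}$. The same holds for the $B_i'$. The matrix $L_1(\mathbf 1_{B_i},\mathbf 1_{B_j'})$ is diagonal, with entries of modulus $|\sigma_e|/(1+\sigma_e^2)\ge1/(2T)$. Hence at least $r$ of the $|\omega_j|$ are at least $R^2/(8T)\ge T^{1/4}$. By \eqref{two-factors}, $r\le4y$. We conclude that $m\le72y+128y$.
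\end{proof}

\subsection{Proof of Proposition \ref{diagrams}}
For a skeleton with a partition into cells, let $k_B$ be the number of closing edges with both ends in the cell $B$. Define the \emph{defect} of the partition and the \emph{weight} of the skeleton by
\begin{align*}
d=m+\sum_B(k_B-2)_+,\qquad\mathsf w(H)=\sum_{\text{partitions}}T^{-(d-600)_+/800}.
\end{align*}

Decompose $G$ into skeletons, and divide $[0,\infty)^n$ according to the partitions provided by Lemma \ref{cells}. On one of these regions, Lemmas \ref{loop}, \ref{split} and \ref{cells} give
\begin{align*}
J_G^{-1/4}\le C^n\prod_HT^{-(m_H-600)_+/800}.
\end{align*}
We integrate $J_G^{-5/4}$ over the loop times by \eqref{loop-est}. For the merging times we have $\ell_v^{-3}dt_v\le ds_v$. So each of them contributes at most $2T$, and at most $3T^{4/5}$ if another merging time in the same cell is fixed. By Lemma \ref{split}, a cell $B$ contains at least $k_B/2$ merging vertices, which gains $T^{-(k_B-2)_+/10}$. Since $N\eps^3T=1$, Lemma \ref{gauss} yields
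\begin{align}\label{one-diagram}
N^{k-1}\int d\nu^{\otimes n}\ |\mathcal A_G|\le C^n\prod_H\mathsf w(H).
\end{align}

It remains to sum over $G$. A \emph{rooted} diagram is one with a distinguished edge; if connected, it has no nontrivial automorphism. By Lemma \ref{count} in the appendix, the total weight of the rooted admissible skeletons with $n$ vertices is at most
\begin{align*}
2nC^n\Big(1201+\sum_{d>1200}T^{d/3200-d/1600}\Big)\le C_1^n .
\end{align*}

A connected rooted diagram is obtained from a skeleton containing the head of the root by splicing at most one connected rooted diagram into each edge. This follows by induction on splittings, because a diagram spliced into an inserted diagram, or next to it, merges with it. We apply the same description to the inserted diagrams, and use the resulting decomposition in \eqref{one-diagram}. Then $G$ is determined by a tree of rooted skeletons, up to at most $4^n$ choices for its closing edges.

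Let $y_h$ be the sum of $(8C_1)^{-n}\prod_H\mathsf w(H)$ over such trees with at most $h$ generations. Then $y_0=0$ and
\begin{align*}
y_{h+1}\le\sum_{n\ge1}8^{-n}(1+y_h)^{2n}.
\end{align*}
So $y_h\le1$ for all $h$. The trees with $n$ vertices in all have total weight at most $(8C_1)^n$, and the proposition follows. \qed

\section{Proof of Theorem \ref{lln}}\label{sec-fock}

\subsection{The Fock Space Ansatz}
For $j=0,1,2$ and Weyl operators $A^{(1)},\dots,A^{(j)}$, let $\mathbf A$ be their tensor product and
\begin{align*}
M^{(j)}(t)=N^{-j}\langle a^j\psi(t),\mathbf A\,a^j\psi(t)\rangle .
\end{align*}
Here $a^j\psi\in\mathfrak h^{\otimes j}\otimes\mathcal F$ is the result of $j$ annihilations. Expand each sector in nested commutators. A word contributes only if each of its components contains one of the particles $1,\dots,j$, because the trace of a commutator vanishes. Summing over the particles that do not occur cancels the factor $e^{-N}$. It follows that the Taylor coefficients of $M^{(1)}$ in $\lambda$ are the numbers \eqref{mn}. Those of $M^{(2)}$ are the coefficients of the product of two such series, plus a sum like \eqref{mn} with prefactor $N^{k-2}/(k-2)!$.

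Opening the commutators produces amplitudes of diagrams. The factors to the left of $\gamma^{\otimes k}$ are the left vertices, in increasing order of time, and the others follow in decreasing order. A diagram has at most $k!$ labellings of its particles, and for each labelling different words correspond to disjoint sets of times. Let $[\,\cdot\,]_{\le K}$ and $[\,\cdot\,]_{>K}$ select powers of $\lambda$. Proposition \ref{diagrams} gives $|m_n|\le C_AC^n$ for $n\le K$. For small $\lambda$ and $\mathbf A=A^*\otimes A$, it also gives
\begin{align}\label{variance}
[M^{(2)}]_{\le K}=|\mathsf m|^2+O(N^{-1}),\qquad\mathsf m:=\sum_{n\le K}\lambda^nm_n .
\end{align}
We must now show that these truncated series describe the true dynamics.

We first reduce to finite dimension. Let $\Pi$ be a projection of finite rank on $\mathfrak h$ with $\Pi\phi=\phi$. Replace $V_{ab}(t)$ by $\mathsf v_{ab}(t)=\Pi_a\Pi_bV_{ab}(t)\Pi_a\Pi_b$, and $A$ by $\Pi A\Pi$. Fix $N$ and let $\Pi\to1$ strongly. Then $\Psi_N$ and the tensors defined below converge in norm, uniformly for $t\le N$. We apply Proposition \ref{diagrams} only to finitely many contractions of these tensors, so its consequences remain valid for large $\Pi$. It is thus enough to prove \eqref{lln-est} for large $\Pi$, with constants independent of $\Pi$.

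Identify $\Pi\mathfrak h$ with $\cc^{\mathsf d}$, and let $d\mu=\pi^{-\mathsf d}e^{-|z|^2}dz$. On $L^2(\mu)$, the operators
\begin{align*}
a=\bd_z=:\bd,\qquad a^*=z-\bar\bd
\end{align*}
are adjoint and satisfy the canonical commutation relations. They act on the first factor of $L^2(\mu)\cong\mathcal F\otimes\mathcal F$, and the entire functions form a copy of $\mathcal F$ (the Bargmann representation). We extend $\mathcal N=a^*\cdot a$ and $\mathcal V=\frac12a^*a^*\cdot\mathsf v\,aa$ to $L^2(\mu)$ by these formulas. This allows us to use cutoffs which are not holomorphic.

The initial state is $e^{F_0}$, with $F_0=-N/2+\sqrt N\phi\cdot z$. Decomposing words into connected components gives $\psi(t)=\exp\sum_{n\ge0}\lambda^nF_n$ as a formal series in $\lambda$. For $n\ge1$,
\begin{subequations}
\begin{align}
F_n(t,z)&=\sum_{k\ge2}\frac{N^{k/2}}{k!}\,c_{n,k}(t)\cdot z^{\otimes k},\label{Fn}\\
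c_{n,k}(t)&=(-i)^n\sum_{\alpha\text{ connected}}\int_{0<t_1<\dots<t_n<t}\mathsf v_{\alpha_n}(t_n)\cdots\mathsf v_{\alpha_1}(t_1)\phi^{\otimes k}.\label{cnk}
\end{align}
\end{subequations}
Let $F=\sum_{n\le K}\lambda^nF_n$. Then
\begin{align}\label{rho}
(i\bd_t-\lambda\mathcal V)e^F=\rho\,e^F,\qquad\rho=-\Big[\frac\lambda2(z\otimes z)\cdot\mathsf v\,(\bd^2F+\bd F\otimes\bd F)\Big]_{>K}.
\end{align}
The coefficients of $\rho$ have the form \eqref{Fn}, with tensors $\rho_{n,k}$ and $K<n\le2K+1$. Up to a factor of modulus one, $\bd_tc_{n,k}$ is \eqref{cnk} with $t_n$ fixed at $t$. The same is true of $\rho_{n,k}$, except that we keep only those words which, after deletion of the last letter, have components of length at most $K$.

Finally, put $z=z_0+w$ with $z_0=\sqrt N\bar\phi$. Then
\begin{align}\label{S}
|e^F|^2d\mu(z)=e^{S(w)}d\mu(w),\qquad S(w)=2\re\sum_{1\le n\le K}\lambda^nF_n(t,z_0+w).
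\end{align}
The function $e^F$ need not be square integrable. We will restrict it to a set on which \eqref{S} is close to an image of the Gaussian measure.

\subsection{Estimates for Polynomials}
We regard $\cc^{\mathsf d}$ as a real Euclidean space in which $\mu$ is the standard Gaussian measure. We write $\nabla$ for its gradient and $\ee$ for integration against $\mu(dw)$. Thus $\nabla f\cdot\nabla g=\bd f\cdot\bar\bd g+\bar\bd f\cdot\bd g$.

A \emph{left block} of order $n$ with $k$ legs is a tensor $N^{k/2}c/k!$, where $c$ is $c_{n,k}$ or $\bd_tc_{n,k}$ with $n\le K$, or $\rho_{n,k}$. Its complex conjugate is a \emph{right block}. A \emph{network} is an ordered list of blocks in which each leg is treated in one of four ways:
\begin{enumerate}[(a)]
\item it is contracted with a leg of a block of the other side;
\item it is evaluated at $z_0$ (at $\bar z_0$ for a right block);
\item it is evaluated at $w$ (at $\bar w$), in which case we call it \emph{free};
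\item it is left as one of several labelled indices.
\end{enumerate}
The value of a network is a tensor-valued polynomial in $w,\bar w$. Its order $n$ is the sum of the orders of its blocks. It has at most $n$ blocks and at most $2n$ legs.

\begin{definition}
A polynomial $P$ is \emph{tame} if
\begin{align*}
P=\sum_{\text{networks}}\frac{\lambda^n\,\mathsf q}{(\text{number of blocks})!}\times(\text{value of the network}),
\end{align*}
where the coefficients $\mathsf q$ do not depend on $\lambda$ or $t$ and satisfy $|\mathsf q|\le C^{n+1}$, and all networks have order $n\le K^4$ and at most $C$ connected components.
\end{definition}

For a tensor-valued polynomial $P$, let
\begin{align*}
Y[P]=\sum_{j\ge0}\frac{|\nabla^jP|^2}{j!},
\end{align*}
with Hilbert--Schmidt norms. By Cauchy--Schwarz,
\begin{align}\label{Y}
|P|^2+|\nabla P|^2\le Y[P],\qquad|\nabla Y[P]|\le2\sqrt{\deg P}\ Y[P].
\end{align}

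\begin{lemma}\label{tame}
\begin{enumerate}[(i)]
\item As long as the order stays at most $K^4$, each of the following operations preserves tameness: sums, products, conjugation, $\nabla$, contraction of indices, selection of orders, averaging over a parameter, $\ee$, and $P\mapsto Y[P]$. So does $\bd_t$, if only the blocks $c_{n,k}$ and their conjugates occur. So does $P\mapsto P(w+u(w))$, if $u$ is a tame vector field made of nonempty connected networks.
\item If $P$ is tame and scalar, the coefficient of $\lambda^n$ in $\ee P$ is at most $N^CC^n$ in modulus.
\end{enumerate}
The same holds, with an extra factor $C_A$ in (ii), if at most four of the contractions (a), (b) carry a Weyl operator.
\end{lemma}

\begin{proof}
(i) The factorial in the definition accounts for the ways of merging ordered lists. So the new coefficient of a network is a sum of products of old coefficients, one for each way in which the operation produces that network. We count these ways.

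For a product, we choose the set of blocks of the first factor, in at most $2^n$ ways. For $Y[P]$ we make the same choice and then label the contractions between the two factors. The factor $1/j!$ cancels the number of labellings, up to a power of $n$ if $P$ has indices of its own. For $\ee$ and for contractions, we choose which contractions are new. For the substitution, we choose the blocks of $P$. The components of the remaining blocks are then the copies of $u$, each attached by one contraction. The other cases are immediate. In each case the number of components stays bounded.

(ii) By (i), it suffices to sum the absolute values of the networks that have only legs of types (a) and (b), with $\mathsf q=1$. This sum factorizes over components, so we consider connected networks. Each contraction of type (a) or (b) is a particle and carries a factor $N$. Suppose there are $k$ particles. Labelling the particles, instead of the blocks and their legs, replaces all the factorials by $1/k!$.

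Now expand the blocks into words. The trace over the second variables turns each $|\phi\rangle\langle\phi|$ into $\gamma$. We obtain integrals of $N^k\mathcal A_G$ over admissible diagrams $G$ whose clusters are the blocks, with some times fixed at $t$. For a labelled diagram, there are at most $C^n$ choices for the types of the blocks and for the fixed times. Given these, different words correspond to disjoint sets of times. By Proposition \ref{diagrams}, with the atom of $\nu$ at $t$, each component of order $n'$ contributes at most $NC^{n'}$.
\end{proof}

We will use only a fixed number of these operations, so the constants do not depend on $N$. Call a quantity \emph{negligible} if it is bounded by $C_AN^C(C|\lambda|)^{K/2}$, uniformly for $0\le t\le N$. Since $K=\lfloor\frac12\log N\rfloor$, finitely many negligible quantities are all $O(N^{-1})$ once $\lambda_0$ is small. This choice of $\lambda_0$ is made last and does not depend on $A$.

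\subsection{An Approximate Transport Map}\label{sec-transport}
For $0\le r\le1$, define the formal series in $\lambda$
\begin{align*}
S_r(w)=\log\int d\mu(w')\ \exp S\big(rw+\sqrt{1-r^2}\,w'\big),\qquad b_r=r^{-1}\nabla S_r .
\end{align*}
By Wick's theorem, $S_r$ is the sum of the connected networks built from the blocks of $S$, with a factor $r$ for each free leg and $1-r^2$ for each contraction of type (a). So the coefficients of $S_r$ and $b_r$ are polynomials in $r$ bounded by $1$. We have $S_1=S$. Also $[S_0]_{\le K}=0$, because $e^F$ agrees with the unit vector $\psi$ up to order $K$. The Ornstein--Uhlenbeck equation $r\bd_re^{S_r}=(w\cdot\nabla-\Delta)e^{S_r}$ reads
\begin{align}\label{continuity}
\bd_rS_r+b_r\cdot\nabla S_r+\operatorname{div}b_r-w\cdot b_r=0 .
\end{align}
This is the continuity equation for the measures $e^{S_r}d\mu$. The formal flow of $b$ from $r$ to $r'$ is $w+u_{r,r'}(w)$, where
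\begin{align*}
u_{r,r'}=\sum_{j\ge1}\int_r^{r'}dr_1\int_{r_1}^{r'}dr_2\cdots\int_{r_{j-1}}^{r'}dr_j\ (b_{r_1}\cdot\nabla)\cdots(b_{r_{j-1}}\cdot\nabla)b_{r_j}.
\end{align*}
It satisfies $(\bd_r+b_r\cdot\nabla)(w+u_{r,r'})=0$. Its networks are connected, and their coefficients are at most $2^n$. Indeed, we choose $j-1$ contractions which cut the network into $j$ pieces, and the $j!$ orderings of the pieces are compensated by the volume of the simplex.

Let a hat denote truncation at order $K$, and put $\Phi_{r,r'}(w)=w+\hat u_{r,r'}(w)$. Then $\hat S_0=0$, $\hat S_1=S$, and
\begin{subequations}
\begin{align}
\bd_r\hat S_r+\hat b_r\cdot\nabla\hat S_r+\operatorname{div}\hat b_r-w\cdot\hat b_r&=e_r:=[\hat b_r\cdot\nabla\hat S_r]_{>K},\label{e-eq}\\
(\bd_r+\hat b_r\cdot\nabla)\Phi_{r,r'}&=E_{r,r'}:=[\hat b_r\cdot\nabla\hat u_{r,r'}]_{>K}.\label{E-eq}
\end{align}
\end{subequations}
We measure these errors along the approximate flow. For a constant $M\ge1$ to be fixed later, let
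\begin{align*}
Y_r=Y[e_r]+\int_0^1dr'\ Y[E_{r,r'}],\qquad X_r=N^{4M}\int_0^1dr'\ Y_{r'}\circ\Phi_{r,r'}.
\end{align*}
The polynomial $N^{-4M}X_r$ is tame and nonnegative, and its orders $n$ satisfy $K<n\le CK^2$. From here on, the constants in a negligible bound may depend on $M$.

\begin{lemma}\label{transport}
Let $\mathcal G=\{X_1<2\}$. There is a diffeomorphism $\Xi$ from an open set $\mathcal G_0\supset\{X_0<1\}$ onto $\mathcal G$ such that $|\Xi-\Phi_{0,1}|\le N^{-M}$, and such that the pullback of $e^Sd\mu$ by $\Xi$ is $(1+O(N^{-M}))d\mu$.
\end{lemma}

\begin{proof}
By Markov's inequality, the maximum on $[0,1]$ of a nonnegative polynomial of degree $j\ge1$ is at most $Cj^2$ times its integral. The integrands in $Y_r$ and $X_r$ are polynomials in $r'$ of degree at most $CK^2$, and $\Phi_{r,r}$ is the identity. Hence
\begin{align}\label{pointwise}
|e_r|^2+\max_{r'}|E_{r,r'}|^2\le K^CN^{-4M}X_r .
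\end{align}

Let $\frac{d}{dr}w_r=\hat b_r(w_r)$, with $X_{r_0}(w_{r_0})<2$ for some $r_0$. By \eqref{E-eq},
\begin{align}\label{almost}
\frac d{dr}\Phi_{r,r'}(w_r)=E_{r,r'}(w_r).
\end{align}
As long as $X_r(w_r)\le10$, \eqref{Y}, \eqref{pointwise} and \eqref{almost} give
\begin{align*}
\Big|\frac d{dr}X_r(w_r)\Big|\le K^CN^{-2M}X_r(w_r).
\end{align*}
So $X_r(w_r)$ changes by a factor of at most $2$. Integrating \eqref{almost} from $r_0$ to $r'$ now gives $|w_{r'}-\Phi_{r_0,r'}(w_{r_0})|\le N^{-M}$. In particular the trajectory exists on all of $[0,1]$.

Let $\Xi$ be the flow from $0$ to $1$, and let $\mathcal G_0$ be the image of $\mathcal G$ under the backward flow. The cases $r_0=1$ and $r_0=0$ give the first two claims. By Liouville's formula and \eqref{e-eq}, the density of the pullback is $\exp\int_0^1dr\,e_r(w_r)$. This is $1+O(N^{-M})$ by \eqref{pointwise}.
\end{proof}

By Lemma \ref{transport}, all polynomials are integrable on $\mathcal G$ against $e^Sd\mu$. If $\deg P\le2K^4$, then \eqref{Y} gives
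\begin{align}\label{moments}
\int_{\mathcal G}d\mu\ |P|^2e^S\le2\,\ee\big(Y[P]\circ\Phi_{0,1}\big).
\end{align}
Let $P$ be tame of order at most $CK^2$. Then the polynomial on the right is tame of order at most $CK^3\le K^4$. By Lemma \ref{tame}, for small $\lambda$ both sides of \eqref{moments} are at most $N^C$, and they are negligible if $P$ has only orders above $K$. Applying this to $X_1P$, and Lemma \ref{tame} to $X_0^2|P\circ\Phi_{0,1}|^2$, we find that
\begin{align}\label{layer}
\nm{\mathbf 1_{1\le X_1<2}\,Pe^F}_{L^2(\mu)}\quad\text{and}\quad\ee\big(\mathbf 1_{X_0\ge1}|P\circ\Phi_{0,1}|\big)\quad\text{are negligible.}
\end{align}

\subsection{Estimates for the Error Terms}
Let $\chi_0:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and supported in $[0,2)$. Our approximate solution is
\begin{align*}
\psi_{\mathrm{approx}}(t,z)=\chi\,e^{F},\qquad\chi=\chi_0\big(X_1(t,z-z_0)\big).
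\end{align*}
This function and its derivatives, multiplied by any polynomial, belong to $L^2(\mu)$. At $t=0$ the tensors $c_{n,k}$ vanish, so $\psi_{\mathrm{approx}}(0)=\psi(0)$.

\begin{prop}\label{norm}
The norm $\nm{\mathbf 1_{\mathcal N=N}(\psi(t)-\psi_{\mathrm{approx}}(t))}$ is negligible.
\end{prop}

\begin{proof}
Put $h=\mathsf v\,\bd^2e^F$. Using \eqref{rho} and $\chi a^*=a^*\chi+\bar\bd\chi$, we compute
\begin{align*}
(i\bd_t-\lambda\mathcal V)\psi_{\mathrm{approx}}=\chi\rho\,e^F+R_0+a^*\cdot R_1+a^*a^*\cdot R_2,
\end{align*}
where
\begin{gather*}
R_0=i(\bd_t\chi)e^F+\frac\lambda2h\cdot\bar\bd^2\chi,\qquad R_1=\lambda\,h\,\bar\bd\chi,\\
R_2=-\frac\lambda2\mathsf v\,(\bd^2\chi+2\bd\chi\otimes\bd F)e^F .
\end{gather*}
The norm of $\chi\rho e^F$ is negligible by \eqref{moments}. Each $R_j$ is supported where $1\le X_1<2$. There $|R_je^{-F}|$ is bounded by a fixed polynomial in
\begin{align*}
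\sqrt N,\quad|\nabla S|,\quad|\nabla^2S|,\quad|\bd_tX_1|,\quad|\nabla X_1|,\quad|\nabla^2X_1| .
\end{align*}
So $\nm{R_j}$ is negligible by \eqref{layer}. Moreover $\nm{\mathbf 1_{\mathcal N=N}(a^*)^j\cdot R_j}\le N^{j/2}\nm{R_j}$.

On the range of $\mathbf 1_{\mathcal N=N}$, the operator $\mathcal V(t)$ is bounded and self-adjoint, whatever the sign of $V$. By unitarity, the error is at most the time integral of the norm of the projected residual. Since $t\le N$, it is negligible.
\end{proof}

\begin{prop}\label{observables}
For a suitable $M$, for small $\lambda$, and for $j=0,1,2$,
\begin{align*}
N^{-j}\langle a^j\psi_{\mathrm{approx}},\mathbf A\,a^j\psi_{\mathrm{approx}}\rangle=[M^{(j)}]_{\le K}+O(N^{-1}).
\end{align*}
\end{prop}

\begin{proof}
Let $\mathcal O=N^{-j}|e^F|^{-2}\langle\bd^je^F,\mathbf A\,\bd^je^F\rangle$, with the inner product of $\mathfrak h^{\otimes j}$. Up to bounded constant factors $\langle\phi,A^{(i)}\phi\rangle$, its terms are tame polynomials with at most two Weyl operators. By \eqref{layer}, the left side differs from $\int_{\mathcal G}d\mu\,\mathcal Oe^S$ by a negligible amount. By Lemma \ref{transport}, \eqref{Y} and \eqref{layer}, this integral equals $\ee(\mathcal O\circ\Phi_{0,1})$, up to a negligible term and an error of size
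\begin{align*}
CN^{-M}\,\ee\big(1+Y[\mathcal O]\circ\Phi_{0,1}\big)\le C_AN^{C_0-M}.
\end{align*}
Neither $\mathcal O$ nor $\Phi_{0,1}$ involves $M$, so $C_0$ does not depend on $M$. We fix $M=C_0+1$.

By Lemma \ref{tame}, $[\ee(\mathcal O\circ\Phi_{0,1})]_{>K}$ is negligible. By \eqref{continuity} and an integration by parts, the formal series $\ee\big(\mathcal O(w+u_{r,1})e^{S_r}\big)$ does not depend on $r$. Comparing $r=0$ with $r=1$, we get
\begin{align*}
[\ee(\mathcal O\circ\Phi_{0,1})]_{\le K}=[\ee(\mathcal Oe^S)]_{\le K}=[M^{(j)}]_{\le K},
\end{align*}
since $e^F$ and $\psi$ agree up to order $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lln}]
Let $\mathcal B=N^{-1}a^*\cdot Aa$. By the commutation relations,
\begin{align*}
\mathcal B^*\mathcal B\le N^{-2}a^*a^*\cdot(A^*\otimes A)aa+N^{-2}\mathcal N .
\end{align*}
Proposition \ref{observables} and \eqref{variance} give $\nm{(\mathcal B-\mathsf m)\psi_{\mathrm{approx}}}^2\le C_AN^{-1}$. The operator $\mathcal B$ commutes with $\mathcal N$, and it has norm at most $1$ where $\mathcal N=N$. By Proposition \ref{norm} and \eqref{sector},
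\begin{align*}
c_N\nm{(\mathcal B-\mathsf m)\Psi_N}\le C_AN^{-1/2}.
\end{align*}
Since $c_N\gtrsim N^{-1/4}$, this is \eqref{lln-est}.
\end{proof}

\section{Application: Derivation of the Boltzmann Equation in $\rr^3$}

By Theorem \ref{lln}, it remains to find the limit of each coefficient $m_n$. In this section $n$, $\tau$ and $A=e^{i(\eps\theta\cdot x+b\cdot p)}$ are fixed, and constants may depend on them.

\begin{prop}\label{limit}
With $f_n^0$ as in \eqref{picard},
\begin{align*}
\lim_{\eps\to0}m_n(\tau/\eps)=\int dxdv\ e^{i(\theta\cdot x+b\cdot v)}f_n^0(\tau,x+\tau v,v).
\end{align*}
\end{prop}

\subsection{Reduction to Binary Collisions}
For $\eta>0$, define the formal series in $\lambda$
\begin{align*}
U_t&=1+\sum_{j\ge1}(-i\lambda)^j\int_{-\infty<t_1<\dots<t_j<t}e^{-\eta(t-t_1)}\,V_{12}(t_j)\cdots V_{12}(t_1),\\
\mathcal C_t(X,Y)&=-i\lambda N\Tr_2\big[V_{12}(t),U_t(X\otimes Y)U_t^*\big].
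\end{align*}
Thus $U_t$ is a damped wave operator. Let $\gamma^\eta=\sum\lambda^n\gamma_n^\eta$ be the formal solution of
\begin{align}\label{op-eq}
\gamma^\eta(t)=\gamma+\int_0^tdt'\ \mathcal C_{t'}\big(\gamma^\eta(t'),\gamma^\eta(t')\big).
\end{align}

\begin{lemma}\label{binary}
We have $\lim_{\eta\to0}\limsup_{\eps\to0}\big|m_n(\tau/\eps)-\Tr\big(A\gamma_n^\eta(\tau/\eps)\big)\big|=0$.
\end{lemma}

\begin{proof}
Consider one of the finitely many diagrams in \eqref{mn}. Let $u,v$ be consecutive letters of a cycle in its particle graph, possibly of length two, and let $a$ be the particle between them. Let $p$ be the unit flow along the line of $a$. Let $p'$ be the unit flow which goes from each letter of the cycle to the next along the line of the particle between them. The two flows overlap exactly on the directed path from $u$ to $v$. So the bilinear form of $\Omega$ takes the value $s_v-s_u$ on $(p,p')$, and
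\begin{align*}
D(G)\ge\frac{|s_u-s_v|}{2n}\ge\frac{|t_u-t_v|}{2n(1+\tau)^2}.
\end{align*}
By Lemmas \ref{gauss} and \ref{loop}, the set where $|t_u-t_v|>R$ for two letters on a common cycle contributes $O(R^{-1/4})$, uniformly in $\eps$.

Outside this set the integrand, including the factor $N^{k-1}$, is $O(T^{1-k})$. The volume is $O(R^nT^\beta)$, where $\beta$ is the number of $2$-connected components of the particle graph, bridges included. We have $\beta\le k-2$ unless the distinct pairs of the word form a tree. So only trees survive as $\eps\to0$.

For a tree, call the set of all vertices with a given pair a \emph{collision}. Any two vertices of a collision form a cycle. Up to an error $O(R^{-1/4})+o(1)$, we may therefore assume that the collisions occupy disjoint time intervals of length at most $R$. In each collision, we keep the last commutator and open the others. We then insert the damping factors of $U_t$ and $U_t^*$, where $t$ is the last time of the collision. This costs $O(\eta R)$. Finally we remove the bound $R$ on the lengths, which again costs $O(R^{-1/4})$.

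Each collision now acts as $X\mapsto-i\lambda[V_{ab}(t),U_tXU_t^*]$ on its pair, with its times restricted so that the intervals are disjoint and lie in $[0,\tau/\eps]$. Go through the collisions backward in time. If one of them involves neither particle $1$ nor a particle of a later collision, the term vanishes, being the trace of a commutator. Otherwise each collision brings in exactly one new particle, since the pairs form a tree. Numbering the particles in this order cancels $(k-1)!$.

The result is the iterated expansion of \eqref{op-eq}, apart from the restrictions on the intervals. For fixed $\eta$, the times that violate them have damped volume $O(T^{k-2})$. By the second bound of Lemma \ref{gauss}, they contribute $O(\eps)$. We let $\eps\to0$, then $\eta\to0$, then $R\to\infty$.
\end{proof}

\subsection{The Limit of One Collision}

\begin{lemma}\label{one-collision}
Fix $\eta>0$. Consider the coefficient of $\lambda^n$ in $\eps^{-1}W_\eps[\mathcal C_0(X,Y)]$ as a bilinear function of $f=W_\eps[X]$ and $g=W_\eps[Y]$. These maps $\mathcal S\times\mathcal S\to\mathcal S$ are equicontinuous in $\eps$, and they converge to $Q_n^\eta$ as $\eps\to0$.
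\end{lemma}

\begin{proof}
Write each of the $n$ factors as $\int d\xi_j\,\widehat V(\xi_j)e^{i\xi_j\cdot(x_1-x_2+t_j(p_1-p_2))}$, with $t_n=0$. Multiplication by one of these exponentials, on either side, translates a Wigner function and multiplies it by a plane wave. Put
\begin{align*}
\zeta=\frac12\sum_j\pm\xi_j,\qquad y=\frac12\sum_j\pm t_j\xi_j,\qquad y'=\sum_jt_j\xi_j,
\end{align*}
with the upper sign for left factors. Replace $\xi_n$ by $\theta'=\eps^{-1}\sum_j\xi_j$. Since $N\eps^2=1$, all powers of $\eps$ cancel. We are left with a finite sum of exponentially damped time integrals of
\begin{align*}
\int d\xi_1\cdots d\xi_{n-1}d\theta'dv_*\ &\prod_j\widehat V(\xi_j)\ e^{iy'\cdot(v-v_*)+i\vartheta}f(x+\eps y,v-\zeta)\\
&\times\int dx_*\ e^{i\theta'\cdot(x-x_*)}g(x_*-\eps y,v_*+\zeta),
\end{align*}
where $\vartheta$ is a real polynomial in the $\xi_j$ and $t_j$. The last integral decays rapidly in $(\theta',v_*+\zeta)$. Derivatives and moments in $(x,v)$ cost only polynomials in the integration variables. So equicontinuity and convergence follow by dominated convergence.

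At $\eps=0$, the integrals in $x_*$ and $\theta'$ evaluate $g$ at $x$, and $\sum_j\xi_j=0$. The same expression results if we freeze $x$ in $f$ and $g$ and integrate over the relative position. In the relative variable, $X\otimes Y$ then becomes $\int dq\ h(q)|e_q\rangle\langle e_q|$, with $e_q=e^{iq\cdot x}$ and $h=f\otimes g$. The relative kinetic energy is $-\Delta$. Performing the time integrals in $U_0$ gives the Born series of \eqref{LS}, so $U_0e_q=\psi_q^\eta$. The integrated Wigner function of $-i\lambda[V,U_0(X\otimes Y)U_0^*]$ at $q'$ is thus
\begin{align*}
\frac{2}{(2\pi)^3}\int dq\ h(q)\im\Big(\mathcal T^\eta(q',q)\overline{\langle e_{q'},\psi_q^\eta\rangle}\Big).
\end{align*}
By \eqref{LS},
\begin{align*}
\langle e_{q'},\psi_q^\eta\rangle=(2\pi)^3\delta(q-q')-\frac{\mathcal T^\eta(q',q)}{|q'|^2-|q|^2-i\eta}.
\end{align*}
Substituting gives \eqref{Leta}, order by order in $\lambda$.
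\end{proof}

\begin{proof}[Proof of Proposition \ref{limit}]
The map $\mathcal C_t$ is $\mathcal C_0$ conjugated by the free evolution. The free evolution over a time $\tau/\eps$ acts on $W_\eps$ exactly as $e^{-\tau v\cdot\nabla_x}$. By \eqref{data}, Lemma \ref{one-collision} and induction on $n$, the recursion \eqref{op-eq} converges to \eqref{picard}. That is,
\begin{align*}
W_\eps[\gamma_n^\eta(\tau/\eps)](x,v)\to f_n^\eta(\tau,x+\tau v,v)\quad\text{in }\mathcal S(\rr^6).
\end{align*}
Now let $\eta\to0$, using Lemma \ref{binary} and Proposition \ref{gwp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\tau$. For large $N$ we have $\tau/\eps\le N$. In the interaction picture at time $\tau/\eps$, the Weyl operator with parameters $(\theta,b)$ becomes the Weyl operator $A$ with parameters $(\theta,b+\tau\theta)$. By Proposition \ref{limit} and the bound $|m_n|\le C_AC^n$,
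\begin{align*}
\sum_{n\le K}\lambda^nm_n(\tau/\eps)\to\widetilde f(\theta,b):=\int dxdv\ e^{i(\theta\cdot x+b\cdot v)}f(\tau,x,v).
\end{align*}
By Theorem \ref{lln}, the contraction $\mathcal B=N^{-1}\sum_aA_a$ satisfies $\nm{(\mathcal B-\widetilde f(\theta,b))\Psi_N}\to0$. For $j$ such operators it follows that
\begin{align*}
\langle\Psi_N,\mathcal B_1\cdots\mathcal B_j\Psi_N\rangle\to\prod_{i=1}^j\widetilde f(\theta_i,b_i).
\end{align*}
Up to $O(j^2/N)$, the left side is the Fourier transform of $W_\eps[\Gamma_N^{(j)}(\tau/\eps)]$ at $(\theta_i,b_i)_{i\le j}$. These Fourier transforms are bounded by $1$, so the convergence also holds in $\mathcal S'$.
\end{proof}

\appendix
\section{Estimates for the Number of Skeletons}

\begin{lemma}\label{count}
Consider admissible skeletons with $n$ vertices, together with a partition into cells of defect $d$. Up to isomorphism, their number is at most $C^nT^{d/3200}$. If $d\le1200$, it is at most $C^n$.
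\end{lemma}

\begin{proof}
Cut all closing edges and all edges between different cells. Inside a cell $B$ with $n_B$ vertices, the lines fall into
\begin{align*}
r_B=k_B+\tfrac12\deg B\le2n_B
\end{align*}
directed paths, which we call \emph{strands}. Call $B$ \emph{large} if $r_B\ge5$. In that case
\begin{align*}
r_B\le5(r_B-4)\le5(k_B-2)_++5\big(\tfrac12\deg B-2\big)_+ .
\end{align*}
Every edge that leaves or enters a cell of degree at least $6$ is defective. Hence
\begin{align}\label{large}
\sum_{B\text{ large}}r_B\le5d .
\end{align}

An edge between cells which is not defective joins two cells of degree $4$ that share at least two edges. So each cell has at most two neighbors through such edges, and this relation arranges the cells in paths and cycles. We list the cells along these paths and cycles. There are at most $C^n$ choices for this arrangement, for the numbers $n_B$ and $r_B$, for the sides of the vertices, and for the set of cut edges which are closing.

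\emph{The interior of the cells.} The interior of $B$ is described by a word of length $n_B$ in pairs of strands, which gives at most $r_B^{2n_B}$ possibilities. The product over the cells that are not large is at most $16^n$. If $d\le1200$, then by \eqref{large} the product over all cells is at most $C^n$.

For general $d$ we use the bound on the clusters. Two clusters on the same side have no particle in common. So we can reorder the word of a large cell $B$ so that the vertices of each cluster are consecutive. Suppose the cluster $c$ has $n_c\le3K$ vertices in $B$, lying on $r_c$ strands. A strand meets at most one left and one right cluster, so $\sum_cr_c\le2r_B$. There are at most $2^{n_B}(4r_B^2)^{r_B}$ choices for the numbers $n_c,r_c$ and for the sets of strands. For any $\beta\in(0,1)$ we have $r\le\beta^{-1}e^{\beta r}$, so the number of words is then at most
\begin{align*}
\prod_cr_c^{2n_c}\le\beta^{-2n_B}\exp\Big(6\beta K\sum_cr_c\Big)\le\beta^{-2n_B}T^{12\beta r_B}.
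\end{align*}
Take $\beta=10^{-6}$. By \eqref{large}, the large cells contribute at most $C^n(16n^2T^{12\beta})^{5d}$.

\emph{The cut edges.} First we restore the defective edges and the closing edges inside large cells. There are at most $6d$ of them, and naming their ends costs at most $(4n^2+1)^{6d}$. After this, each cell has at most four loose incoming ends and four loose outgoing ends. Each of these is joined to an end in the same cell or in one of its two neighbors. This leaves at most $C^n$ choices.

If $d\le1200$, the powers of $n$ are absorbed in $C^n$. In general $n\le K^4$ and $60\beta<1/3200$, so the total is at most $C^nT^{d/3200}$ for large $T$.
\end{proof}

\end{document}
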